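# Local harmonic analysis for $\Phi^4_3$ on arbitrary Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bailleul, Dang, Ferdinand & Tô proved microlocal bounds for the kernels of the dynamical $\Phi^4_3$ model on a closed manifold, and used them to build the $\Phi^4_3$ measure there. We remove compactness from the bounds and from the construction of the measure, with no assumption of completeness, curvature or volume growth in its place. We find the exact wavefront sets of the propagators and show that the scaling exponents are optimal. We then construct on every Riemannian $3$-manifold two canonical non-Gaussian $\Phi^4_3$ measures, invariant under all isometries and with quartic exponential tails. On a closed manifold both equal the known measure.

**Contents.** 1. Introduction. 2. Microlocal estimates without compactness. 3. Local estimates for the transformed equation. 4. Solutions on an open set. 5. Extremal solutions and their laws.

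## 1 – Introduction

The theories of Hairer [Hai] and of Gubinelli, Imkeller & Perkowski [GIP] give a meaning in dimension $3$ to the equation
$$\mathcal Lu=\sqrt2\,\xi-u^3,\qquad \mathcal L:=\partial_t+P,\quad P:=1-\Delta, \tag{1.1}$$
where $\xi$ is a spacetime white noise. The $\Phi^4_3$ measure can then be built as an equilibrium of (1.1). Bailleul, Dang, Ferdinand & Tô did this on closed manifolds in [BDFT1], relying on the kernel estimates of [BDFT2, Theorem 1.1]. We sharpen these estimates, prove them on every manifold, and use their local character to solve (1.1) on every $3$-manifold.

Throughout, $(M,g)$ is a smooth connected Riemannian manifold without boundary. It need not be complete.

*§1 – The kernels.* Let $H_t(x,y)$ be the minimal heat kernel of $P$. Writing $t$ for the difference of the two time variables, set
$$\mathcal L^{-1}:=\mathbf 1_{t>0}H_t,\qquad G_r:=\int_{|t|+2r}^\infty H_s\,ds,\qquad G_r^{(p)}:=(G_r)^p,\qquad G:=G_0 .$$
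The resonant kernel of [BDFT2] in the chart with index $i$ is
$$[\odot_i](x,y,z):=\sum_{|k-\ell|\le1}P^i_k(x,y)\widetilde P^i_\ell(y,z).$$
Here $P^i_k$ and $\widetilde P^i_k$ are the Littlewood-Paley block of index $k$, multiplied on both sides by fixed cut-off functions. The block has its frequencies in $\{2^k\le|\theta|\le2^{k+2}\}$ if $k\geq1$, and in $\{|\theta|\le4\}$ if $k=0$. We use three cones, with their zero sections removed:
$$\Gamma_{\mathbf d}:=N^*\{t=0,\,x=y\},\qquad \Gamma_0:=N^*\{t=0\},$$
$$\Gamma_\odot:=\big\{(x,x,x;\theta_1,\theta_2-\theta_1,-\theta_2):\ \tfrac18|\theta_1|\le|\theta_2|\le8|\theta_1|\big\}.$$

In a chart, write $y=x+h$ and $K_\lambda(t,x,h):=K(\lambda^2t,x,\lambda h)$. We say that $K\in\mathcal S^a_\Gamma$ if $WF(K)\subset\Gamma$ and $(\lambda^{-a}K_\lambda)_{0<\lambda\le1}$ is bounded in $\mathcal D'_\Gamma$ near the diagonal. For $[\odot_i]$ one scales $(x-y,y-z)$. The arguments below are the same in any coordinates in which the diagonal is $\{h=0\}$, which covers the scaling fields of [BDFT2].

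Theorem 1.1 of [BDFT2] concerns closed $3$-manifolds and $p\le3$. It places $\mathcal L^{-1}$, $\Delta\mathcal L^{-1}$, $G_r^{(p)}$ and $[\odot_i]$ in the spaces $\mathcal S^a_\Gamma$ with $a=-3,-5,-p,-6$. The cones are respectively $\Gamma_{\mathbf d}$, $\Gamma_{\mathbf d}$, $\Gamma_{\mathbf d}\cup\Gamma_0$ and $N^*\{x=y=z\}$.

**Theorem 1.1 –** *Let $M$ have dimension $d\ge3$ and let $1\le p<\frac{d+2}{d-2}$ be an integer.*

*(a) Let $K$ be $\mathcal L^{-1}$, $\Delta\mathcal L^{-1}$ or $G^{(p)}$, and let $a$ be $-d$, $-d-2$ or $-p(d-2)$ respectively. Then $WF(K)=\Gamma_{\mathbf d}$ and $K\in\mathcal S^a_{\Gamma_{\mathbf d}}$, and $a$ cannot be increased. Locally, for $(t,h)\neq0$,*
$$|\partial_t^j\partial_x^\gamma\partial_h^\alpha K|\lesssim\big(|t|^{1/2}+|h|\big)^{a-2j-|\alpha|}. \tag{1.2}$$

*(b) For $r>0$ one has $WF(G_r^{(p)})=\Gamma_0$. Let $a=-p(d-2)$, $0\le\sigma\le2$ and $a-\sigma>-d-2$. Then $r^{-\sigma/2}\big(G_r^{(p)}-G^{(p)}\big)$ is bounded in $\mathcal S^{a-\sigma}_{\Gamma_{\mathbf d}\cup\Gamma_0}$, uniformly in $0<r\le1$.*

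*(c) One has $[\odot_i]\in\mathcal S^{-2d}_{\Gamma_\odot}$, and the exponent cannot be increased.*

*(d) If two manifolds contain the same open set $(U,g)$, their kernels $\mathcal L^{-1}$, $\Delta\mathcal L^{-1}$, $G$ differ on $\mathbb R\times U^2$ by smooth functions. The bounds in (a) and (b) over $U$ do not depend on $M\setminus U$.*

Thus two of the cones of [BDFT2] shrink, even for closed $M$. The component $\Gamma_0$ is created by the regularization and disappears at $r=0$. The cone $\Gamma_\odot$ is a proper subset of the conormal bundle.

*§2 – The $\Phi^4_3$ measures of a Riemannian $3$-manifold.* On a closed $3$-manifold set $\xi_r:=e^{-rP}\xi$ and
$$\mathcal R_r(u):=\mathcal Lu+u^3-3(a_r-b_r)u-\sqrt2\,\xi_r,\qquad a_r:=\frac{r^{-1/2}}{4\sqrt2\,\pi^{3/2}},\quad b_r:=\frac{|\log r|}{16\pi^2}.$$
It is proved in [BDFT1] that the solutions of $\mathcal R_r(u_r)=0$ with a given initial condition in $\mathcal C^{-1/2-\varepsilon}$ converge in probability as $r\to0$. The limit dynamics is Markovian and has a non-Gaussian invariant measure, which is unique [Bai]. (We take $b_r$ from [BDFT1]; half this value is printed in [BDFT2].)

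On a general $M$, a *solution* of (1.1) is a distribution that is locally a limit of functions $u_r$ with $\mathcal R_r(u_r)\to0$. The regularization is computed in any closed manifold containing the relevant piece of $M$. Section 4 makes this precise and shows that the choice is irrelevant.

**Theorem 1.2 –** *Let $M$ have dimension $3$. Almost surely, (1.1) has a largest solution $u_M^+$ and a smallest solution $u_M^-$ on $\mathbb R\times M$. They are measurable functions of $\xi$, with paths in $C(\mathbb R;\mathcal C^{-1/2-\varepsilon}_{\rm loc}(M))$ for all $\varepsilon>0$. Denote by $\nu_M^\pm$ the law of $u_M^\pm(0)$.*

*(a) The maps $\xi\mapsto u^\pm_M$ commute with time translations and with isometries. The measures $\nu_M^\pm$ are invariant under the isometries of $M$, and mixing along any sequence of isometries that leaves every compact set. For a connected open set $U\subset M$,*
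$$u_U^-\le u_M^-\le u_M^+\le u_U^+\quad\text{on }\mathbb R\times U,$$
*and $u_U^\pm-u_M^\pm\to0$ locally uniformly along any increasing exhaustion $U\uparrow M$.*

*(b) Each of $u_M^\pm$ is a stationary Markov process adapted to $\xi$.*

*(c) For a connected open set $U\subset M$ and $\chi\in C_c^\infty(U)$, there are $c,C>0$ depending only on $(U,g,\chi)$ such that*
$$\int\exp\big(c\,\|\chi\phi\|^4_{\mathcal C^{-3/4}}\big)\,\nu^\pm_M(d\phi)\le C .$$
*The measures $\nu_M^\pm$ are not Gaussian.*

*(d) If $M$ is closed, then $u_M^+=u_M^-$ and $\nu_M^\pm$ is the measure of [BDFT1].*

This gives, for instance, $\Phi^4_3$ measures on hyperbolic space and on the cylinders $\Sigma\times\mathbb R$ that have all the symmetries of these spaces. No subsequence is chosen and no parameter is small. Item (c) is new already on closed curved manifolds, where exponential moments are listed as an open problem in [BDFT1, Section 1.1]. We do not prove reflection positivity, we do not solve the Cauchy problem from every initial condition, and we do not claim that $\nu^+_M=\nu_M^-$ on non-compact manifolds.

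The paper is organised as follows. Section 2 proves Theorem 1.1. Section 3 gives local estimates for the equation that results from the Jagannath & Perkowski transform. Section 4 defines solutions on open sets, and Section 5 proves Theorem 1.2. Our only input on renormalization is the closed-manifold convergence result quoted as Theorem 4.1.

**Related works.**

- On manifolds, the closest works are [BDFT1, BDFT2, Bai]. Hairer & Singh [HSi] solve (1.1) for short times on compact manifolds. Broux, Singh & Steele [BSS] construct renormalized models for variable coefficients. Chen & Yang [CY] treat metric measure spaces when Wick renormalization suffices. We know of no earlier construction of the measure on a non-compact curved $3$-manifold.

- On $\mathbb R^3$ the dynamical construction is in [MoW, GH]. Duch, Hairer, Yi & Zhao [DHYZ] prove global well-posedness there. At small coupling they also prove uniqueness of the invariant measure and all the Osterwalder-Schrader axioms, which is more than we obtain in that setting. Quartic tails in flat space are due to Hairer & Steele [HSt]. Their proof tilts the Gibbs measure, while ours uses only the equation.

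- Several ideas are borrowed. Lemma 2.1 is a form of Kac's principle of not feeling the boundary, and the heat asymptotics are classical. The change of unknown is from [JP]. Bounds independent of the initial data come from Mourrat & Weber [MW], and bounds independent of the boundary data from Moinat & Weber [MoW]. Extremal states are standard for attractive particle systems [Lig]; see [BDV] for SPDEs on the line. Gess & Tsatsoulis [GT] used order preservation for (1.1) on the torus. Deducing tails from Cameron-Martin shifts follows Friz & Oberhauser [FO]. Shifts of the noise are also the mechanism of the uniqueness proof in [Bai].

*Notation – On a closed manifold we write $\mathcal C^\alpha:=B^\alpha_{\infty,\infty}$, with norm $\|\cdot\|_\alpha$. For an open subset $D$ of spacetime, $w\in C\mathcal C^\alpha(D)$ means that $\chi w\in C(\mathbb R;\mathcal C^\alpha)$ for all $\chi\in C_c^\infty(D)$.*

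## 2 – Microlocal estimates without compactness

Every relatively compact open subset of $M$ is isometric to an open subset of a closed connected manifold. Indeed, one can double a smooth compact connected domain that contains its closure in its interior, and extend the metric. In this section $|z|:=|t|^{1/2}+|h|$, and $(\tau,\eta,\theta)$ is dual to $(t,x,h)$.

**2.1 – Locality.**

**Lemma 2.1 –** *Let $M$ and $M'$ both contain $(U,g)$. Then $E:=\mathbf 1_{t>0}(H^M_t-H^{M'}_t)$ is smooth on $\mathbb R\times U^2$. On compact subsets of $U^2$, each derivative of $E$ is $O(\min(t,1)^ne^{-t})$ for all $n$, with constants independent of $M$ and $M'$.*

**Proof –** Both kernels $\mathbf 1_{t>0}H_t$ are fundamental solutions of $\partial_t+P_x$ and of $\partial_t+P_y$. Hence $(2\partial_t+P_x+P_y)E=0$ on $\mathbb R\times U^2$.

Since $H_t\ge0$ and $\int H_t(x,y)\,dy\le e^{-t}$, the $L^1$ norm of $E$ on $[t-1,t+1]$ times a compact set is $O(e^{-t})$. Interior parabolic estimates give smoothness and the same bound for all derivatives. As $E=0$ for $t<0$, Taylor's formula provides the factor $t^n$. ▷

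The two kernels $G$ differ by $\int_{|t|}^\infty E(s)\,ds$. This function is smooth because $E$ is flat at $s=0$. So item (d) holds, provided we prove the pointwise bounds on closed manifolds.

**2.2 – Pointwise bounds.** On a closed manifold one has, near the diagonal and for $t\le1$,
$$H_t(x,x+h)=t^{-d/2}\widetilde A\big(\sqrt t,h/\sqrt t,x\big),\qquad \widetilde A(0,X,x)=(4\pi)^{-d/2}e^{-g_x(X,X)/4}. \tag{2.1}$$
Here $\widetilde A$ is smooth, and rapidly decreasing in $X$ with all its derivatives. Off the diagonal $H_t$ and its derivatives are $O(t^\infty)$, and for $t\ge1$ they are $O(e^{-t})$. See [BGV, Chapter 2] or [BDFT2, Theorem 4.5].

It follows that $\mathcal L^{-1}$ is smooth off $\{t=0,x=y\}$ and satisfies (1.2) with $a=-d$. Applying $\Delta$ gives (1.2) with $a=-d-2$. For $G$, the space derivatives are bounded by
$$1+\int_{|t|}^1(\sqrt s+|h|)^{-d-|\alpha|}\,ds\lesssim|z|^{2-d-|\alpha|}.$$
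The time derivatives are given by the identity
$$\partial_tG(t)=\mathcal L^{-1}(-t)-\mathcal L^{-1}(t).$$
Its right-hand side is smooth across $t=0$ when $x\ne y$. So $G$ is smooth off $\{t=0,x=y\}$ and satisfies (1.2) with $a=2-d$. The Leibniz rule gives (1.2) for $G^{(p)}$.

Finally, $G_r^{(p)}(t)=G^{(p)}(|t|+2r)$. By (1.2) and the mean value theorem, for $t\neq0$,
$$\big|\partial_t^j\partial_x^\gamma\partial_h^\alpha\big(G_r^{(p)}-G^{(p)}\big)\big|\lesssim\min\Big(1,\frac r{|z|^2}\Big)|z|^{a-2j-|\alpha|}\le r^{\sigma/2}|z|^{a-\sigma-2j-|\alpha|}. \tag{2.2}$$

**2.3 – Upper bounds on the wavefront sets.**

**Lemma 2.2 –** *Let $a>-d-2$. A locally integrable kernel that is smooth off $\{z=0\}$ and satisfies (1.2) belongs to $\mathcal S^a_{\Gamma_{\mathbf d}}$. If this holds only off $\{t=0\}$, the kernel belongs to $\mathcal S^a_{\Gamma_{\mathbf d}\cup\Gamma_0}$. The seminorms are controlled by the constants in (1.2).*

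**Proof –** The kernels $\lambda^{-a}K_\lambda$ satisfy (1.2) uniformly in $\lambda$. So all their $x$-derivatives are bounded in $L^1_{\rm loc}$. After multiplication by a cut-off, their Fourier transforms are $O((1+|\eta|)^{-n})$ for all $n$. This is rapid decay in every closed cone that avoids $\{\eta=0\}$, which is the fibre of $\Gamma_{\mathbf d}$.

Away from $\{z=0\}$, the family is bounded in $C^\infty$ in the first case. In the second case it is bounded in $C^\infty$ off $\{t=0\}$. Near $\{t=0\}$ its $(x,h)$-derivatives are bounded, which gives rapid decay away from the $\tau$-axis. ▷

The lemma applies to $\mathcal L^{-1}$ and $G^{(p)}$, and by (2.2) to the difference in (b). In the rescaled variables $\lambda^2\Delta_y$ has coefficients bounded in $C^\infty$, so $\Delta\mathcal L^{-1}\in\mathcal S^{-d-2}_{\Gamma_{\mathbf d}}$.

**2.4 – Optimality.** Let $K$ be $\mathcal L^{-1}$ or $G^{(p)}$, and set $q_t:=(4\pi t)^{-d/2}e^{-g_x(h,h)/4t}$. By (2.1), Lemma 2.1 and dominated convergence, $\lambda^{-a}K_\lambda$ converges pointwise off $\{z=0\}$ to
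$$K^0=\mathbf 1_{t>0}\,q_t\qquad\text{or}\qquad K^0=\Big(\int_{|t|}^\infty q_s\,ds\Big)^p. \tag{2.3}$$
By (1.2) the convergence holds in $L^1_{\rm loc}$, and in $C^\infty$ off $\{z=0\}$. The limits are not zero, so $a$ cannot be increased. The same holds for $\Delta\mathcal L^{-1}$, whose limit is the Laplacian in $h$ of $\mathbf 1_{t>0}q_t$.

Fix $(\tau,\theta)$ with $\theta\ne0$, and a cut-off $\chi\ge0$ that does not vanish identically on $\{z=0\}$. Then
$$\lambda^{-a-d-2}\,\widehat{\chi K}\Big(\frac\tau\lambda,0,\frac\theta\lambda\Big)=\int\chi(\lambda^2t,x,\lambda h)\,\lambda^{-a}K_\lambda\,e^{-i(\lambda\tau t+\theta\cdot h)}\,dt\,dx\,dh .$$
Split the integral smoothly at $|z|\simeq1$. In the outer part, integrate by parts $n>a+d+2$ times in $h$. A derivative of $\chi$ brings a factor $\lambda\lesssim|z|^{-1}$, so the new integrand is dominated by the integrable function $|z|^{a-n}$. As $\lambda\to0$ the integral therefore tends to
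$$\int\chi(0,x,0)\,\widehat{K^0}(t,x,\theta)\,dt\,dx,$$
where the Fourier transform is taken in $h$.

For $t\ne0$, the function $K^0(t,x,\cdot)$ is a superposition of centred Gaussians with non-negative weights, and it is not zero for $t>0$. So the limit is positive, and $\widehat{\chi K}$ does not decay rapidly along the ray through $(\tau,0,\theta)$. Hence $WF(K)$ contains $\Gamma_{\mathbf d}\cap\{\theta\neq0\}$. So does $WF(\Delta\mathcal L^{-1})$, as $\Delta_y$ is elliptic there. Wavefront sets are closed, and (a) follows.

For $r>0$, the kernel $G_r^{(p)}$ is a smooth function of $(|t|,x,y)$, so its wavefront set lies in $\Gamma_0$. Its time derivative jumps at $t=0$ by $-2pG_r^{p-1}H_{2r}<0$. Thus it is singular at every point of $\{t=0\}$. Being real, it has both rays of $\Gamma_0$ in its wavefront set. This proves (b).

**2.5 – The resonant kernel.** In the chart, $[\odot_i]=\Phi(x,y,z)\,R(x-y,y-z)$. Here $\Phi\in C_c^\infty$ is not identically zero on the diagonal, and
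$$\widehat R(\theta_1,\theta_2)=m(\theta_1,\theta_2):=\sum_{|k-\ell|\le1}\psi_k(\theta_1)\psi_\ell(\theta_2),$$
with $\psi_k$ the Littlewood-Paley multipliers. The function $m$ is a symbol of order $0$. It is supported in the union of a fixed ball and of the cone $\{\frac18|\theta_1|\le|\theta_2|\le8|\theta_1|\}$.

The Fourier transform of $\lambda^{2d}R(\lambda\,\cdot)$ is $m(\cdot/\lambda)$. It is supported in the same set, and its derivatives of order $n$ are $O(|\theta|^{-n})$ uniformly in $\lambda\le1$. The derivative bounds make the family bounded in $C^\infty$ off the origin. Multiplication by the rescaled $\Phi$ and by a cut-off convolves the Fourier transform with a bounded family of Schwartz functions. The support property then gives uniform rapid decay outside $\Gamma_\odot$.

Along $\lambda=2^{-j}$, the functions $m(\cdot/\lambda)$ converge boundedly to a function that is continuous off the origin and equals $1$ on $\{\theta_1=\theta_2\neq0\}$. So the exponent $-2d$ is optimal. This proves (c) and completes the proof of Theorem 1.1. ▷

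## 3 – Local estimates for the transformed equation

This section is deterministic. Let $N$ be a closed $3$-manifold and $I$ a compact interval. A *set of coefficients* is a tuple
$$\mathbf c=(A,B,Z_0,Z_1,Z_2)\in C(I\times N)\times C(I;\mathcal C^{-1/10})\times C(I;\mathcal C^{-3/5})^3,$$
where $A>0$ and $B$ is a vector field. We write $|\mathbf c|$ for its norm plus $1/\min A$. We study
$$\mathcal Lv=F_{\mathbf c}(v):=B\cdot\nabla v-Av^3+Z_2v^2+Z_1v+Z_0. \tag{3.1}$$
A solution on an open set $D\subset I\times N$ is an element of $C\mathcal C^{6/5}(D)$ that satisfies (3.1). This is a local notion.

We use the usual product, embedding and interpolation estimates [BCD; BDFT2, Section 2]. We also use $\|e^{-tP}w\|_\beta\lesssim t^{-(\beta-\alpha)/2}\|w\|_\alpha$ for $\alpha\le\beta$. In particular,
$$\|F_{\mathbf c}(w)\|_{-3/5}\lesssim(1+\|w\|_{L^\infty})^2(1+\|w\|_{6/5}).$$
If $\chi$ is a cut-off and $w=v$ on its support, then
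$$\mathcal L(\chi v)=\chi F_{\mathbf c}(w)-2\nabla\chi\cdot\nabla w+w(\partial_t-\Delta)\chi. \tag{3.2}$$
Duhamel's formula then shows that every solution belongs to $C\mathcal C^{13/10}(D)$.

Below, $Q=(t_1,t_2)\times U$ with $U\subset N$ open, $K\subset U$ is compact, and $\delta>0$.

**3.1 – A local energy estimate.** The drift $B$ is too rough for a direct energy estimate. We remove it with a weight that solves the adjoint equation.

**Proposition 3.1 –** *Let $p\ge4$ be even and let $f$ be continuous. Any solution of $\mathcal Lv=F_{\mathbf c}(v)+f$ on $Q$ satisfies, for $t_1+\delta\le t<t_2$,*
$$\int_Kv(t)^p\le C\Big(1+\int_Q|f|^{\frac{p+2}3}\Big).$$
*The constant depends only on $p,K,U,\delta$ and a bound on $|\mathbf c|$.*

**Proof –** *1. The weight.* Consider on $[t-\tau,t]\times N$ the equation
$$\rho(s)=1-\int_s^te^{(s'-s)\Delta}\operatorname{div}(\rho B)(s')\,ds'.$$
Since $\operatorname{div}(\rho B)\in\mathcal C^{-11/10}$, the integral operator has norm $O(\tau^{1/20}|\mathbf c|)$ on $C([t-\tau,t];\mathcal C^{4/5})$. For a small $\tau<\delta$ depending on $|\mathbf c|$, there is thus a solution with $\|\rho\|_{4/5}\lesssim1$ and $\frac12\le\rho\le2$. It satisfies $\partial_s\rho+\Delta\rho=\operatorname{div}(\rho B)$.

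*2. The identity.* Choose a smooth $0\le\chi\le1$ that is compactly supported in $U$ in space, vanishes at time $t-\tau$, and equals $1$ on $\{t\}\times K$. Set $m:=2p+4$, $\zeta:=\chi^m$ and $\varphi:=v^p/p$. Then
$$\partial_s\varphi=\Delta\varphi+B\cdot\nabla\varphi-(p-1)v^{p-2}|\nabla v|^2+v^{p-1}\Big(-v-Av^3+\sum_{j}Z_jv^j+f\Big).$$
Testing against $\rho\zeta$ and using the equation for $\rho$ gives
$$\begin{aligned}\frac d{ds}\int\rho\zeta\varphi&+\int\rho\zeta\big((p-1)v^{p-2}|\nabla v|^2+Av^{p+2}+v^p\big)\\&=\big\langle\rho(\partial_s+\Delta)\zeta+(2\nabla\rho-\rho B)\cdot\nabla\zeta,\varphi\big\rangle+\sum_{j=0}^2\langle\rho Z_j,\zeta v^{p-1+j}\rangle+\int\rho\zeta fv^{p-1}.\end{aligned} \tag{3.3}$$
The regularities of $v,\partial_sv,\rho,\partial_s\rho$ are $\frac{13}{10},-\frac7{10},\frac45,-\frac65$. Every product in this computation thus involves exponents with positive sum, and the identities follow by mollification.

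*3. The estimate.* Set
$$\mathcal E:=1+\int\chi^m\big(v^{p+2}+v^{p-2}|\nabla v|^2\big).$$
Each bracket in (3.3) has the form $\langle Z,w\rangle$ with $\|Z\|_{-3/5}\lesssim1$. Here $w=\chi^mv^{p+1}$, or $w=\chi^{m-2}v^q$ with $q\in\{p-1,p\}$. Hölder's inequality gives
$$\int\chi^n|v|^\ell\lesssim\mathcal E^{\frac\ell{p+2}}\qquad(0\le\ell\le p+2,\ n\ge2\ell).$$
Moreover,
$$\chi^m|v|^p|\nabla v|\le\chi^m\big(v^{p-2}|\nabla v|^2+v^{p+2}\big),\qquad \chi^{m-2}|v|^{q-1}|\nabla v|\le\chi^mv^{p-2}|\nabla v|^2+\chi^{m-4}|v|^{2q-p}.$$
In all cases we get $\|w\|_{L^1}\lesssim\mathcal E^{\frac{p+1}{p+2}}$ and $\|w\|_{W^{1,1}}\lesssim\mathcal E$. Therefore
$$|\langle Z,w\rangle|\lesssim\|w\|_{B^{3/5}_{1,1}}\lesssim\|w\|_{L^1}^{2/5}\|w\|_{W^{1,1}}^{3/5}\lesssim\mathcal E^{1-\frac2{5(p+2)}}.$$
For the last term of (3.3), use $|f||v|^{p-1}\le\varepsilon v^{p+2}+C_\varepsilon|f|^{(p+2)/3}$. The second integral on the left of (3.3) is at least $c(\mathcal E-1)$, so it absorbs all these terms up to a constant. We obtain
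$$\frac d{ds}\int\rho\zeta\varphi\le C+C\int_U|f|^{(p+2)/3},$$
and we integrate from $t-\tau$ to $t$. ▷

**3.2 – Regularity and compactness.**

**Proposition 3.2 –** *(i) Let $\chi\in C_c^\infty(U)$. Any solution of (3.1) on $Q$ satisfies $\|\chi v(t)\|_{13/10}\le C$ for $t_1+\delta\le t<t_2$. The constant depends only on $\chi,U,\delta$ and a bound on $|\mathbf c|$.*

*(ii) Let $\mathbf c_n\to\mathbf c$, and let $v_n$ be solutions on $D$ for $\mathbf c_n$. Then a subsequence converges in $C\mathcal C^{6/5}(D)$ to a solution for $\mathbf c$.*

*(iii) A continuous function on $Q$ that is a solution on $Q\setminus\{t=s\}$ is a solution on $Q$.*

**Proof –** (i) Choose spacetime cut-offs $\chi_j$, $j\ge0$, with $\chi_0=1$ on $[t_1+\delta,t_2)\times\operatorname{supp}\chi$ and $\chi_{j+1}=1$ on $\operatorname{supp}\chi_j$. We can ask that $\|\chi_j\|_{C^3}\le C^{j+1}$, and that all of them be supported in $\{t\ge t_1+\delta/2\}$ and in a fixed compact subset of $U$. Fix $t<t_2$ and set
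$$M_j:=1+\sup_{s\le t}\|\chi_jv(s)\|_{13/10}.$$
By Proposition 3.1, $w=\chi_{j+1}v$ is bounded in $L^{100}\subset\mathcal C^{-3/100}$. Interpolation gives $\|w\|_{L^\infty}\lesssim M_{j+1}^{3/133}$ and $\|w\|_{6/5}\lesssim M_{j+1}^{123/133}$. By (3.2) and Duhamel's formula,
$$M_j\le C^{j+1}M_{j+1}^{\vartheta},\qquad \vartheta=\tfrac{129}{133}<1 .$$
For a given $v$ the numbers $M_j$ grow at most geometrically, so $M_j^{\vartheta^j}\to1$. Iterating gives $M_0\le C^{\sum_j(j+1)\vartheta^j}$.

(ii) By (i) and the equation, $\partial_tv_n$ is locally bounded in $\mathcal C^{-7/10}$. The Arzelà-Ascoli theorem and interpolation give a convergent subsequence, and $F_{\mathbf c}(v)$ is continuous in $(\mathbf c,v)$.

(iii) Take $s=0$. By (i) applied for $t<0$, the function $v(0)$ is locally in $\mathcal C^{13/10}$. Take nested cut-offs $\chi_j$ in space only. For small $0<\eta<\tau$ set
$$M_j:=1+\sup_{\eta<t<\tau}(t-\eta)^{13/20}\|\chi_jv(t)\|_{13/10}.$$
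As $v$ is locally bounded, $\|\chi_{j+1}v(t)\|_{6/5}\lesssim(t-\eta)^{-3/5}M_{j+1}^{12/13}$. Duhamel's formula from time $\eta$ gives $M_j\le C^{j+1}M_{j+1}^{12/13}$, with $C$ independent of $\eta$. As in (i), $M_0\le C$. Letting $\eta\to0$, we get $\|\chi v(t)\|_{6/5}\lesssim t^{-3/5}$ for every cut-off $\chi$.

We may now use Duhamel's formula from time $0$. It improves a local bound $t^{-\beta}$ in $\mathcal C^{6/5}$, with $\frac1{10}\le\beta<1$, to $t^{-\beta+1/10}$. After six steps $v$ is locally bounded in $\mathcal C^{6/5}$, and after one more in $\mathcal C^{13/10}$. Interpolation with the continuity of $v$ gives $v\in C\mathcal C^{6/5}(Q)$, and the equation holds across $t=0$. ▷

**3.3 – Stability and comparison.** In Proposition 3.3 (ii) and Proposition 3.4 we assume that $\mathbf c$ is a limit of smooth coefficients. Those of Section 4 are, because they lie in slightly better spaces.

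**Proposition 3.3 –** *(i) Let $I=[t_1,t_2]$ and $w\in C(I;\mathcal C^{6/5})$, with $\mathcal Lw-F_{\mathbf c}(w)=R\in C(I;\mathcal C^{-3/5})$. Let $\mathbf c_n\to\mathbf c$ and $R_n\to R$. For large $n$, the problem*
$$\mathcal Lw_n-F_{\mathbf c_n}(w_n)=R_n,\qquad w_n(t_1)=w(t_1),$$
*has a unique solution in $C(I;\mathcal C^{6/5})$, and $w_n\to w$.*

*(ii) If $v,v'\in C(I;\mathcal C^{6/5})$ solve (3.1) and $v(t_1)<v'(t_1)$, then $v\le v'$.*

**Proof –** (i) The difference $e=w_n-w$ must solve
$$e(t)=\int_{t_1}^te^{-(t-s)P}\big(F_{\mathbf c_n}(w+e)-F_{\mathbf c}(w)+R_n-R\big)(s)\,ds .$$
The right-hand side is a continuous polynomial in $(e,\mathbf c_n,R_n)$. Its differential in $e$ is a Volterra operator with kernel $O((t-s)^{-9/10})$, which has spectral radius $0$. The implicit function theorem gives $w_n$, and the singular Gronwall lemma gives uniqueness.

(ii) Apply (i) to $v$ and $v'$ with smooth $\mathbf c_n$, and use the classical comparison principle. ▷

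**Proposition 3.4 –** *Let $V\Subset V'$ be smooth domains of $N$, with $V=V'=N$ allowed. Set $Q=(-k,k)\times V$ and $Q'=(-k-1,k+1)\times V'$. There is a solution $w$ of (3.1) on $Q$ such that, for every $s$, every solution $v$ on $Q'\cap\{t<s\}$ satisfies $v\le w$ on $Q\cap\{t<s\}$.*

**Proof –** By Proposition 3.2 (i) there is a constant $L$, independent of $v$ and $s$, with $|v|\le L-1$ on $\overline Q\cap\{t<s\}$.

Take smooth $\mathbf c_n\to\mathbf c$. Since $A_n>0$, large positive constants are supersolutions and large negative constants are subsolutions. So there is a classical solution $w_n$ on $Q$ that is continuous on $\overline Q$ and equals $L$ on the parabolic boundary [Lie]. By Proposition 3.2 (ii), a subsequence converges to a solution $w$.

Fix $v$ and $s'<s$. Let $\chi\in C_c^\infty(Q'\cap\{t<s\})$ equal $1$ near $\overline Q\cap\{t\le s'\}$. Apply Proposition 3.3 (i) to $\chi v$, with $R_n=R$. Since $R=0$ near $\overline Q\cap\{t\le s'\}$, we obtain classical solutions $v_n$ for $\mathbf c_n$ near this set, which converge uniformly to $v$. For large $n$ they are smaller than $L$. Classical comparison gives $v_n\le w_n$, and hence $v\le w$. ▷

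## 4 – Solutions on an open set

**4.1 – The transform on a closed manifold.** A *model* is a triple $\mathfrak m=(N,\xi,t_0)$, made of a closed connected Riemannian $3$-manifold, a white noise on $\mathbb R\times N$ and a time. With $\mathcal L^{-1}$ integrating from $-\infty$, set
$$X_r:=\sqrt2\,\mathcal L^{-1}\xi_r,\qquad Y_r:=\mathcal L^{-1}(X_r^2-a_r),\qquad\Psi_r:=\mathcal L^{-1}(X_r^3-3a_rX_r).$$
Let $v_{{\rm ref},r}$ vanish at time $t_0$ and solve
$$\mathcal Lv_{{\rm ref},r}=3e^{3Y_r}\big((X_r^2-a_r)\Psi_r-b_r(X_r+\Psi_r)\big).$$
Set $\Theta_r:=e^{-3Y_r}v_{{\rm ref},r}-\Psi_r$. The Leibniz rule gives the identity of Jagannath & Perkowski [JP]:
$$\mathcal R_r\big(X_r+\Theta_r+e^{-3Y_r}v\big)=e^{-3Y_r}\big(\mathcal Lv-F_{\mathbf c_r}(v)\big). \tag{4.1}$$
Dropping the index $r$ and writing $T:=9|\nabla Y|^2-3b-3Y$, the coefficients are
$$A=e^{-6Y},\qquad B=-6\nabla Y,\qquad Z_2=-3e^{-3Y}(X+\Theta),\qquad Z_1=T-6X\Theta-3\Theta^2,$$
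$$Z_0=Tv_{\rm ref}-6\big(\nabla Y\cdot\nabla v_{\rm ref}-be^{3Y}\Psi\big)-e^{3Y}(3X\Theta^2+\Theta^3).$$

We quote the following result. It combines the convergence of the enhanced noise in [BDFT1] with [BDFT2, Theorem 3.13]; see also [Bai, Section 1].

**Theorem 4.1 ([BDFT1, BDFT2]) –** *Let $\varepsilon>0$ and let $I\subset(t_0,\infty)$ be a compact interval. As $r\to0$, the fields $X_r$ and $Z_{j,r}$ converge in probability in $C(I;\mathcal C^{-1/2-\varepsilon})$, the field $\Theta_r$ in $C(I;\mathcal C^{1/2-\varepsilon})$, and the field $Y_r$ in $C(I;\mathcal C^{1-\varepsilon})$.*

We denote the limits by $X,\Theta,Y,\mathbf c$. The theorem also applies to $\xi+\mathfrak h$ with $\mathfrak h\in C_c^\infty(\mathbb R\times N)$, because its law is equivalent to that of $\xi$.

For an open set $D\subset(t_0,\infty)\times N$ and a smooth function $f$, define
$$\operatorname{Sol}_{\mathfrak m}(D,f):=\big\{X+\Theta+e^{-3Y}v\ :\ v\in C\mathcal C^{6/5}(D),\ \mathcal Lv=F_{\mathbf c}(v)+e^{3Y}f\big\}.$$
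We omit $f$ when it is zero, and we call $v$ the *remainder* of the solution. The correspondence between a solution and its remainder preserves the order.

**Lemma 4.2 –** *Let $r\to0$ along a sequence for which the convergences of Theorem 4.1 are almost sure. Almost surely, for all $D$ and $f$, one has $u\in\operatorname{Sol}_{\mathfrak m}(D,f)$ if and only if $u$ is the limit in $\mathcal D'(D)$ of functions $u_r\in C\mathcal C^{6/5}(D)$ with $\mathcal R_r(u_r)\to f$ in $C\mathcal C^{-3/5}(D)$. One can then choose $u_r=O(r^{-3/10})$ locally uniformly.*

**Proof –** If $u$ has remainder $v$, set $u_r:=X_r+\Theta_r+e^{-3Y_r}v$. By (4.1),
$$\mathcal R_r(u_r)=e^{-3Y_r}\big(F_{\mathbf c}(v)-F_{\mathbf c_r}(v)+e^{3Y}f\big)\longrightarrow f .$$
The size bound follows from $X_r=e^{-rP}X$ and $X\in C(I;\mathcal C^{-3/5})$.

Conversely, define $v_r$ by $u_r=X_r+\Theta_r+e^{-3Y_r}v_r$. By (4.1) it solves (3.1) for $\mathbf c_r$, with $e^{3Y_r}\mathcal R_r(u_r)$ added to $Z_{0,r}$. After cutting off this term, Proposition 3.2 (ii) applies on every relatively compact open subset of $D$. So a subsequence of $v_r$ converges to a solution of $\mathcal Lv=F_{\mathbf c}(v)+e^{3Y}f$, and $u=X+\Theta+e^{-3Y}v$. ▷

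**4.2 – Independence of the model.**

**Proposition 4.3 –** *(i) Let $\mathfrak m^1,\mathfrak m^2$ be two models whose manifolds contain the same open set $(U,g)$. Assume that their noises agree on $J\times U$, where $J$ is an open interval after both initial times. The joint law of the noises is otherwise arbitrary. Then almost surely $\operatorname{Sol}_{\mathfrak m^1}(D)=\operatorname{Sol}_{\mathfrak m^2}(D)$ for all open $D\subset J\times U$.*

*(ii) Let $\mathfrak h\in C_c^\infty(\mathbb R\times N)$. Almost surely, $\operatorname{Sol}_{(N,\xi+\mathfrak h,t_0)}(D)\subset\operatorname{Sol}_{(N,\xi,t_0)}(D,\sqrt2\,\mathfrak h)$ for all $D$.*

**Proof –** Choose a sequence $r_n\le2^{-n}$ along which the data of both models converge almost surely.

(i) Fix $t_1\in J$, and set on $J\times U$
$$W_r(t):=\sqrt2\int_{t_1}^t(\xi^1_r-\xi^2_r)(s)\,ds .$$
Let $U'\Subset U$, and let $\chi\in C_c^\infty(U)$ equal $1$ near $\overline{U'}$. For $x\in U'$, the function $W_r$ is a linear combination of three Wiener integrals, with kernels
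$$\chi(y)(H^1_r-H^2_r)(x,y),\qquad(1-\chi(y))H^1_r(x,y),\qquad(1-\chi(y))H^2_r(x,y).$$
These kernels and all their derivatives are $O(r^\infty)$. This follows from Lemma 2.1 for the first one, and from off-diagonal decay for the other two. We apply Doob's inequality in Sobolev spaces and the Borel-Cantelli lemma. Almost surely along $(r_n)$, the function $W_r$ and all its space derivatives are then $O(r^\infty)$, locally uniformly on $J\times U$.

Let $u\in\operatorname{Sol}_{\mathfrak m^1}(D)$, with approximations $u_r=O(r^{-3/10})$ given by Lemma 4.2. Then
$$\mathcal R^2_r(u_r-W_r)=\mathcal R^1_r(u_r)-PW_r+(u_r-W_r)^3-u_r^3+3(a_r-b_r)W_r .$$
The terms after $\mathcal R^1_r(u_r)$ sum to $O(r^\infty)$, and $u_r-W_r\to u$. Lemma 4.2 gives $u\in\operatorname{Sol}_{\mathfrak m^2}(D)$. The other inclusion is symmetric.

(ii) The operator $\mathcal R_r$ for $\xi$ equals the one for $\xi+\mathfrak h$ plus $\sqrt2\,e^{-rP}\mathfrak h$. This last term tends to $\sqrt2\,\mathfrak h$ uniformly, and Lemma 4.2 applies again. ▷

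Now let $\xi$ be a white noise on $\mathbb R\times M$. A *model over* $U\Subset M$ is a model whose manifold contains $(U,g)$ and whose noise extends $\xi|_{\mathbb R\times U}$. Such models exist on an enlarged probability space. Fix a sequence of them, over sets that increase to $M$ and with $t_0\to-\infty$.

**Definition 4.4 –** *A solution of (1.1) on an open set $D\subset\mathbb R\times M$ is a distribution $u$ such that each point of $D$ has a neighbourhood $D'\subset(t_0,\infty)\times U$ with $u\in\operatorname{Sol}_{\mathfrak m}(D')$, for some model $\mathfrak m$ of the sequence, over $U$.*

By Proposition 4.3, the condition then holds for every model of the sequence that covers the point. Two sequences of models almost surely define the same solutions.

## 5 – Extremal solutions and their laws

We now prove Theorem 1.2. By Lemma 4.2, $u$ is a solution for $\xi$ if and only if $-u$ is a solution for $-\xi$. So we set $u^-(\xi):=-u^+(-\xi)$ and study $u^+$.

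We use twice the following fact. If a random variable almost surely equals a copy of itself that is conditionally independent given a $\sigma$-field, then it is measurable for the completion of that $\sigma$-field.

**5.1 – Construction and covariance.** Exhaust $M$ by connected smooth domains $V_k\Subset V_{k+1}$, with $V_k=M$ if $M$ is closed. Set $Q_k:=(-k,k)\times V_k$. Apply Proposition 3.4 in a model that covers $\overline{Q_{k+1}}$. It gives a solution $w_k$ of (1.1) on $Q_k$ that dominates, before time $s$, every solution on $Q_{k+1}\cap\{t<s\}$.

In particular $w_{k+1}\le w_k$ on $Q_k$. In any fixed model, the remainders of the $w_k$ decrease, and they are precompact by Proposition 3.2 (ii). So $w_k$ converges to a solution $u^+$ on $\mathbb R\times M$, with $w_k-u^+\to0$ locally uniformly. For every $s\le\infty$,
$$u^+|_{t<s}\ \text{ is the largest solution on }(-\infty,s)\times M. \tag{5.1}$$
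The regularity of the paths is that of $X$.

*Measurability.* Let $\varphi\ge0$ be a test function, and set
$$m_k:=\sup\{u(\varphi):u\text{ is a solution on }Q_k\}.$$
By Proposition 3.2 (ii), $m_k$ is an upper semicontinuous function of $(X,\Theta,Y,\mathbf c)$. Since $m_{k+1}\le w_k(\varphi)\le m_k$, the limit $u^+(\varphi)$ is a random variable.

By (5.1) and Proposition 4.3, the restriction $u^+|_{t<s}$ does not change if we resample the noise after time $s$ and the auxiliary noises of the models. It is therefore a measurable function of $\xi|_{(-\infty,s)\times M}$.

*Proof of (a).* Isometries and time translations map models to models, so they preserve solutions and hence the largest one. This gives covariance, stationarity and the invariance of $\nu_M^+$.

Any square integrable function of $\xi$ can be approximated by functions of the noise in a compact set, and the noises in disjoint sets are independent. This gives mixing along isometries that leave every compact set. It also gives ergodicity in time.

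Solutions restrict to solutions, so $u_M^+\le u^+_U$ on $\mathbb R\times U$. If $U\supset V_{k+1}$, then $u_M^+\le u_U^+\le w_k$ on $Q_k$. The convergence as $U\uparrow M$ follows. ▷

**5.2 – The Markov property.** Let $\xi^1,\xi^2$ be copies of $\xi$ that are conditionally independent given $\big(u^+(0),\xi|_{t>0}\big)$. Let $u^1,u^2$ be the corresponding largest solutions, so that $u^1(0)=u^2(0)$. Take models over $U$ with the same manifold $N$, the same auxiliary noise and $t_0<0$. Their noises agree for $t>0$, so
$$(X^1-X^2)(t)=e^{-tP}(X^1-X^2)(0)\qquad(t\ge0).$$
Each $u^i-X^i$ is a continuous function. Hence the distribution $(X^1-X^2)(0)$ is continuous on $U$. By off-diagonal decay, $X^1-X^2$ is continuous on $[0,\infty)\times U$.

Let $\widetilde u$ equal $u^1$ for $t\le0$ and $u^2$ for $t>0$. Then $\widetilde u-X^1$ is continuous, so the remainder of $\widetilde u$ in the first model is continuous. By Proposition 4.3, $\widetilde u$ is a solution for $\xi^1$ off $\{t=0\}$. By Proposition 3.2 (iii), it is a solution everywhere. Maximality gives $u^2\le u^1$ for $t\ge0$, and symmetry gives equality.

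Thus $u^+|_{t\ge0}=\Phi\big(u^+(0),\xi|_{t>0}\big)$ for a measurable map $\Phi$. By covariance the same map works at every time. The future noise is independent of the past of $u^+$, so (b) follows. ▷

**5.3 – Quartic tails.** Choose a neighbourhood $V\Subset U$ of $\operatorname{supp}\chi$, and a model over $V$ with $t_0=-2$ whose manifold $N$ is built from $(U,g)$ alone. From now on in this proof, $\xi$ denotes the noise on $\mathbb R\times N$. Set
$$S(\xi):=\sup\big\{\|\chi u(0)\|_{-3/4}:u\in\operatorname{Sol}((-1,1)\times V)\big\}.$$
This is a random variable, by upper semicontinuity again. It dominates $\|\chi u_M^\pm(0)\|_{-3/4}$, and its law does not depend on $M\setminus U$.

Fix an orthonormal basis of $L^2(\mathbb R\times N)$ made of smooth compactly supported functions. We identify $\xi$ with its sequence of coordinates, and regard $S$ as a Borel function on $\mathbb R^{\mathbb N}$. Let $\mathcal H$ be the countable group of finite rational combinations of basis elements.

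By Proposition 4.3 (ii), a solution for $\xi+\mathfrak h$ has the form $X+\Theta+e^{-3Y}v$, where the data are those of $\xi$ and
$$\mathcal Lv=F_{\mathbf c}(v)+\sqrt2\,e^{3Y}\mathfrak h .$$
Proposition 3.1 with $p=4$ gives $\|\chi v(0)\|_{L^4}^4\le C(\xi)(1+\|\mathfrak h\|_{L^2}^2)$. Since $L^4\subset\mathcal C^{-3/4}$, we obtain
$$\Lambda(\xi):=\sup_{\mathfrak h\in\mathcal H}\frac{S(\xi+\mathfrak h)}{1+\|\mathfrak h\|_{L^2}^{1/2}}<\infty\quad\text{almost surely.}$$
Choose $\Lambda_0$ such that $\mathcal A:=\{\Lambda\le\Lambda_0\}$ has probability at least $\frac12$. Set
$$\varrho(\xi):=\inf\{\|\mathfrak h\|_{L^2}:\mathfrak h\in\mathcal H,\ \xi-\mathfrak h\in\mathcal A\}.$$
By construction,
$$S\le\Lambda_0(1+\varrho^{1/2}). \tag{5.2}$$

The function $\varrho_m:=\min(\varrho,m)$ satisfies $|\varrho_m(\xi+\mathfrak h)-\varrho_m(\xi)|\le\|\mathfrak h\|_{L^2}$ for $\mathfrak h\in\mathcal H$. Its conditional expectation given the first $n$ coordinates has the same property for rational shifts in $\mathbb R^n$. The mollifications of this expectation are continuous, hence $1$-Lipschitz.

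For a $1$-Lipschitz function $F$ of a standard Gaussian vector, one has $\mathbb Ee^{\lambda(F-\mathbb EF)}\le e^{\lambda^2/2}$ for all real $\lambda$ [Led]. By bounded convergence this inequality passes to $\varrho_m$. Taking $\lambda=-1$ and using $\varrho_m=0$ on $\mathcal A$ gives $\mathbb E\varrho_m\le2$. Letting $m\to\infty$, we get
$$\mathbb Ee^{\lambda\varrho}\le e^{2\lambda+\lambda^2/2}\qquad(\lambda\ge0).$$
So $\varrho$ has Gaussian tails, and (5.2) gives $\mathbb Ee^{cS^4}<\infty$ for some $c>0$.

A Gaussian measure with these moments is a Dirac mass. Suppose that $u^+(0)$ were deterministic. The difference of two independent copies of $X(0)$ would then be a continuous Gaussian field on $V$, so it would have a locally bounded covariance. This covariance is $2G(0,x,y)$, which is unbounded near the diagonal by (2.3). This contradiction completes the proof of (c). ▷

**5.4 – Closed manifolds.** Let $M$ be closed. We work in the model $(M,\xi,-1)$, where $u^\pm$ have remainders $v^\pm$. We first show that a shift of the noise brings $u^+$ below $u^-$.

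By Picard iteration, (3.1) has a solution $v'$ on some $[0,\tau]\times M$ with $v'(0)=v^-(0)-1$. Take $\tau$ rational and so small that $v'<v^-$ on $[0,\tau]$. Let $\beta(t)$ be smooth, equal to $1$ near $0$ and to $0$ near $\tau$. Set $w:=\beta v^++(1-\beta)v'$. Then $R:=\mathcal Lw-F_{\mathbf c}(w)$ belongs to $C([0,\tau];\mathcal C^{-11/20})$ and vanishes near both endpoints.

So $R$ is a limit in $C([0,\tau];\mathcal C^{-3/5})$ of functions $\sqrt2\,e^{3Y}\mathfrak h$ with $\mathfrak h\in C_c^\infty((0,\tau)\times M)$. We can take these $\mathfrak h$ in a deterministic countable family. By Proposition 3.3 (i), for one of them the solution of
$$\mathcal Lv=F_{\mathbf c}(v)+\sqrt2\,e^{3Y}\mathfrak h,\qquad v(0)=v^+(0),$$
exists on $[0,\tau]$ and satisfies $v(\tau)<v^-(\tau)$.

By adaptedness, $u^+(\xi+\mathfrak h)$ and $u^+(\xi)$ agree at time $0$. By Proposition 4.3 (ii) and uniqueness, $v$ is thus the remainder of $u^+(\xi+\mathfrak h)$ on $[0,\tau]$. The forcing vanishes after time $\tau$, so Proposition 3.3 (ii) gives
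$$u^+(\xi+\mathfrak h)(t)\le u^-(\xi)(t)\qquad(t\ge\tau).$$

By (c) and the ergodic theorem, the time averages of $\langle u^\pm(t),1\rangle$ converge almost surely to $\mathbb E\langle u^\pm(0),1\rangle$. The same is true with $\xi+\mathfrak h$ in place of $\xi$, for all $\mathfrak h$ in the countable family, by equivalence of the laws. Hence
$$\mathbb E\langle u^+(0)-u^-(0),1\rangle\le0 .$$
The function $u^+-u^-$ is non-negative, continuous and stationary, so it vanishes.

Finally, let $\mu$ be an invariant measure of the dynamics of [BDFT1]. Start this dynamics at time $-k-1$ from an independent initial condition with law $\mu$. It is a limit in probability of solutions of $\mathcal R_r(u_r)=0$, which are smooth in space after the initial time. By Lemma 4.2 it is a solution on $Q_{k+1}$.

Its value at time $0$ has law $\mu$, and lies between $w_k(0)$ and the analogous lower bound. As $k\to\infty$, both bounds converge to $u^+(0)=u^-(0)$. So $\mu=\nu_M^\pm$, which proves (d) and completes the proof of Theorem 1.2. ▷
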